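# Online variance minimization with one matrix–vector product per trial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hazan, Kale and Warmuth (COLT 2010) asked whether the regret of Matrix Hedge can be achieved in $O(n^2)$ time per trial. We show that it can. Our algorithm stores one complex vector and multiplies it once by each loss matrix. It is Oja's rule with a random *complex* step size, drawn once at the start. On every loss sequence whose best fixed loss is at most $\hat L$, its expected regret is at most $\sqrt{2\hat L\ln(en)}+\ln(en)$. The method extends to rank-$k$ online PCA and, with polylogarithmic overhead, to high-probability bounds. For adversaries that see the learner's past samples, we prove that the $\tilde O(T^{1/4})$ matrix–vector products per trial used by earlier algorithms are necessary. We also show that fast matrix multiplication circumvents this barrier.

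## 1. Introduction

### The problem

Fix $1\le k<n$. In trial $t=1,\dots,T$ a learner chooses, possibly at random, a real rank-$k$ orthogonal projector $P_t$. A real symmetric matrix $A_t$ with $0\preceq A_t\preceq I$ is then revealed, and the learner loses $\langle P_t,A_t\rangle=\operatorname{tr}(P_tA_t)$.

Put $S_t=A_1+\dots+A_t$, and let $L^*$ be the sum of the $k$ smallest eigenvalues of $S_T$. The regret is $\sum_t\langle P_t,A_t\rangle-L^*$. In the *gain* version the regret is $G^*-\sum_t\langle P_t,A_t\rangle$, where $G^*$ is the sum of the $k$ largest eigenvalues.

The loss version with $k=1$ is online variance minimization [WK06]. Matrix Hedge [TRW05, WK06, AK07] samples $P_t$ with mean proportional to $e^{\eta S_{t-1}}$, where $\eta<0$. Given $\hat L\ge L^*$, its expected regret is at most $\sqrt{2\hat L\ln n}+\ln n$. However, it needs a matrix exponential in every trial. Hazan, Kale and Warmuth [HKW10] asked whether regret of this order is possible in $O(n^2)$ time per trial, the time needed to read $A_t$.

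### Previous results

For $k=1$ the best results known to us are the following. Here $\tilde O$ hides factors polylogarithmic in $n$ and $T$.

| Algorithm | Expected regret | Work per trial |
|---|---|---|
| Matrix Hedge | $\sqrt{2\hat L\ln n}+\ln n$ | a full matrix exponential |
| Perturbed leader [GHM15, KW15] | $\tilde O(\sqrt{nT})$ | a leading eigenvector |
| Compressed leader [AL17] | $\tilde O(\sqrt T)$ | $\tilde O(T^{1/4})$ products with $S_{t-1}$ |
| Rank-one sketch [CDST19] | $O(\sqrt{T\ln n})$ | $\tilde O(T^{1/4})$ products with $S_{t-1}$ |
| **Theorem 1** | $\sqrt{2\hat L\ln(en)}+\ln(en)$ | **one complex product with $A_t$** |

For general $k$, Kotłowski and Warmuth [KW15] compute one leading eigenspace per trial. Their regret is $2k\sqrt{nT}$ in general and $2n^{1/4}\sqrt{kT}$ for rank-one gains. For $k\le n/2$ and large $T$, the respective minimax rates are $\Theta(k\sqrt{T\ln(n/k)})$ and $\Theta(\sqrt{kT})$ [NKW16].

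Oja's rule [Oja82] uses one product per trial. It has Hedge-type regret when the $A_t$ commute [Gar23], but a recent preprint [Lin26] reports linear regret for oblivious rank-one gains.

### New results

We count exact arithmetic operations. As is customary, a thin singular value decomposition of an $n\times 2k$ matrix is charged $O(nk^2)$; none is needed when $k=1$. Define

$$
\Lambda=\sum_{i=1}^{n-k}\sum_{j=1}^{k}\frac1{i+j-1}\ \le\ \sum_{s=1}^{n-1}\frac{\min(s,k)}{s}\ \le\ k\ln\frac{en}{k}.
$$

**Theorem 1.** *There is a randomized algorithm that stores $O(nk)$ numbers and, in trial $t$, multiplies $A_t$ by $k$ complex vectors and performs $O(nk^2)$ further operations. For every sequence $A_1,\dots,A_T$, its expected regret is at most*

- *$\sqrt{2\hat L\Lambda}+\Lambda$ for losses, given a positive bound $\hat L\ge L^*$;*
- *$\sqrt{2\hat G\Lambda}$ for gains, given a positive bound $\hat G\ge G^*$.*

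The case $k=1$ answers the question of [HKW10], with the same leading constant as Matrix Hedge. For $k\le n/2$, taking $\hat G=kT$ gives the minimax rate in $O(kn^2)$ time per trial. For rank-one gains given as vectors, we get regret $\sqrt{2kT\ln(en/k)}$ in $O(nk^2)$ time per trial. This is within a factor $O(\sqrt{\ln(en/k)})$ of minimax.

The remaining theorems concern losses with $k=1$.

**Theorem 2 (high probability).** *Let $\hat L\ge\max(L^*,1)$ and $\delta\in(0,1)$. There is an algorithm using $m=O(\ln^3(2+\hat L)\ln(2/\delta))$ complex products with $A_t$ per trial whose regret on any fixed sequence is $O(\sqrt{\hat L\ell}+\ell)$ with probability at least $1-\delta$, where $\ell=\ln(nm/\delta)$.*

In Theorem 1 the mean $\mathbb EP_t$ is a function of $A_1,\dots,A_{t-1}$. Nature may therefore choose $A_t$ knowing this density matrix, as in [HKW10], but it does not see the samples. An *adaptive* adversary, the model of [AL17, CDST19], may also use $P_1,\dots,P_{t-1}$.

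Let $\mathrm{MM}(n,d)$ be the cost of multiplying an $n\times n$ matrix by an $n\times d$ matrix.

**Theorem 3 (adaptive adversaries, upper bound).** *Let $1\le d\le n$ and $\hat L\ge\Lambda$. There is an algorithm with expected regret at most $\sqrt{2\hat L\Lambda}+\Lambda+2$ against every adaptive adversary for which $L^*\le\hat L$ always holds. Its amortized cost per trial is*
$$O\big(\mathrm{MM}(n,d)+\mathrm{MM}(n,n)\,d^{-1}\log T\big).$$

Take $d=\lceil n^{0.4}\rceil$. We have $\mathrm{MM}(n,n)=O(n^{2.38})$ by [CW90] and $\mathrm{MM}(n,d)=O(n^{2.011})$ by [LU18]. The cost is therefore $O(n^{2.011}+n^{1.98}\log T)$. The recent bound $\mathrm{MM}(n,\sqrt n)=n^{2+o(1)}$ of [Uzn26] lowers the first term to $n^{2+o(1)}$.

A *query learner* accesses the losses only as follows. Before playing in trial $t$, it may submit vectors $v\in\mathbb R^n$, and for each one it receives $A_1v,\dots,A_{t-1}v$. Its other computation is unrestricted.

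**Theorem 4 (adaptive adversaries, lower bound).** *Let $p,T\ge1$ be integers and $n\ge6400(p+1)^4T^2$. For every randomized query learner making at most $pT$ queries in total, there is an adaptive adversary with $L^*=0$ that forces expected regret at least $T/(10240(p+1)^2)$.*

So regret $\tilde O(\sqrt T)$ against adaptive adversaries requires $\tilde\Omega(T^{1/4})$ products per trial. The algorithms of [AL17, CDST19] are thus optimal in this model up to logarithmic factors. On fixed sequences, two real products per trial suffice by Theorem 1.

### The idea

The prediction of Matrix Hedge is the gradient of the smoothed maximum eigenvalue $Y\mapsto\ln\operatorname{tr}e^Y$. In offline optimization, d'Aspremont [dA08] showed that this gradient can be replaced by a low-rank surrogate computed from matrix–vector products. The optimal rate survives because the error in the method's potential inequality stays bounded instead of accumulating.

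Our online algorithm also uses a low-rank surrogate, one that takes a single step of subspace iteration per trial. Such a surrogate need not meet the uniform per-step accuracy condition of [dA08], so we bound the error in the potential directly. With a suitable random complex step, the expected potential of our one vector is at least that of Matrix Hedge minus $0.58$, for every $T$ (Lemma 7).

The step distribution and the interpolation argument come from the multivariate Golden–Thompson inequality of Sutter, Berta and Tomamichel [SBT17]. We apply that argument to factors that are *linear* in $A_t$.

## 2. The error does not accumulate

Throughout, $\theta$ has the logistic density

$$\beta_0(\theta)=\frac{\pi}{2(\cosh\pi\theta+1)} .$$

Equivalently, $\theta=\frac1\pi\ln\frac{\xi}{1-\xi}$ with $\xi$ uniform on $(0,1)$. In particular $\Pr(|\theta|>x)\le2e^{-\pi x}$.

We use Hirschman's three-lines theorem ([Hir52]; see [SBT17, Theorem 3.1]). If $f$ is entire and bounded on the strip $0\le\operatorname{Re}z\le1$, then for $0<s<1$,

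$$
\ln|f(s)|\le\int_{\mathbb R}\Big[(1-s)\beta_{1-s}(y)\ln|f(iy)|+s\,\beta_s(y)\ln|f(1+iy)|\Big]dy ,
$$

where $\beta_s(y)=\frac{\sin\pi s}{2s(\cosh\pi y+\cos\pi s)}$ is a probability density.

**Lemma 5.** *Suppose in addition that $f(0)=1$ and $|f|\le1$ on the imaginary axis. Then $\ln|f(1+i\theta)|$ is integrable and*
$$\mathbb E\ln|f(1+i\theta)|\ge\operatorname{Re}f'(0).$$

*Proof.* Let $c$ be an upper bound for $\ln|f|$ on the strip. Dropping the nonpositive first term in Hirschman's inequality gives

$$\frac{\ln|f(s)|}{s}\le c-\int\beta_s(y)\big(c-\ln|f(1+iy)|\big)\,dy .$$

As $s\downarrow0$, the left side tends to $\operatorname{Re}f'(0)$ and $\beta_s\to\beta_0$ pointwise. The integrand is nonnegative, so Fatou's lemma gives both claims. ∎

Fix a real $\eta\neq0$, a real symmetric matrix $B$, and real symmetric matrices $0\preceq A_t\preceq I$. We take $B=0$ in all applications except Section 5. Define

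$$
F_t(z)=I+(e^{\eta z/2}-1)A_t,\qquad M(z)=F_T(z)\cdots F_1(z)\,e^{\eta zB/2},\qquad Y=\eta(B+S_T).
$$

The matrix $F_t(z)$ is normal. Its eigenvalues are $1-a+ae^{\eta z/2}$, where $a\in[0,1]$ ranges over the eigenvalues of $A_t$. It is therefore invertible unless $e^{\eta z/2}$ is a negative real number. This has probability zero for every random $z$ used below.

By convexity, $|1-a+a\zeta|^2\le1-a+a|\zeta|^2$ for all $\zeta\in\mathbb C$. Hence

$$
F_t(z)^*F_t(z)\preceq I+(e^{\eta\operatorname{Re}z}-1)A_t. \tag{1}
$$

Write $\sigma_1\ge\dots\ge\sigma_n$ for the singular values of $M(1+i\theta)$, and $\lambda_1\ge\dots\ge\lambda_n$ for the eigenvalues of $Y$.

**Lemma 6.** *Let $1\le j\le n$, and let the columns of $V\in\mathbb R^{n\times j}$ be orthonormal eigenvectors for $\lambda_1,\dots,\lambda_j$. Then*

$$
\mathbb E\sum_{r\le j}\ln\sigma_r^2\ \ge\ \mathbb E\ln\big|\det\big(V^\top M(1+i\theta)V\big)\big|^2\ \ge\ \sum_{r\le j}\lambda_r .
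$$

*Proof.* The first inequality holds pointwise, because compression does not increase singular values.

For the second, let $f(z)=\det(V^\top M(z)V)$. This function is entire and bounded on the strip. For imaginary $z$, each $F_t(z)$ is a contraction by (1) and $e^{\eta zB/2}$ is unitary, so $|f(z)|\le1$. Since $M(0)=I$ and $M'(0)=Y/2$, we have $f(0)=1$ and $f'(0)=\frac12\operatorname{tr}(V^\top YV)$. Apply Lemma 5. ∎

Lemma 6 suffices for Theorems 1 and 2. For Theorem 3 we need a version for a smooth potential. Let $u$ be uniform on the unit sphere of $\mathbb C^n$ and independent of $\theta$. Put

$$\Phi(Y)=\mathbb E\ln(u^*e^Yu).$$

This is the complex analogue of the potential in [CDST19]. The majorization step in the next proof is in the spirit of [HKT17].

**Lemma 7.** *Let $H_{n-1}=\sum_{j<n}1/j$. Then*

$$\mathbb E\ln\|M(1+i\theta)u\|^2\ \ge\ \Phi(Y)\ \ge\ \ln\operatorname{tr}e^Y-H_{n-1}.$$

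*Moreover $\Phi(0)=0$, and $\Phi$ is 1-Lipschitz in the operator norm.*

*Proof.* Let $\phi(x)=\mathbb E\ln\sum_r|u_r|^2e^{x_r}$. This function is symmetric, convex, coordinatewise increasing, and 1-Lipschitz in the sup norm. By unitary invariance $\Phi(Y)=\phi(\lambda)$. Clearly $\Phi(0)=0$, and Weyl's inequality gives the Lipschitz claim.

Let $x=(\ln\sigma_r^2)_r$. Its partial sums are bounded above, so Lemma 6 shows that $x$ is integrable and that $\mathbb Ex$ weakly majorizes $\lambda$. Symmetric increasing convex functions are monotone under weak majorization. By unitary invariance and Jensen's inequality,

$$\mathbb E\ln\|M(1+i\theta)u\|^2=\mathbb E\phi(x)\ge\phi(\mathbb Ex)\ge\phi(\lambda).$$

Finally, put $p_r=e^{\lambda_r}/\operatorname{tr}e^Y$. Concavity of the logarithm gives

$$\phi(\lambda)\ge\ln\operatorname{tr}e^Y+\sum_rp_r\,\mathbb E\ln|u_r|^2 .$$

Since $|u_r|^2\sim\mathrm{Beta}(1,n-1)$, we have $\mathbb E\ln|u_r|^2=-H_{n-1}$. ∎

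The potential of Matrix Hedge is $\ln\operatorname{tr}e^Y-\ln n$, and $H_{n-1}-\ln n<0.58$. This is the bounded total error announced in the introduction.

## 3. The algorithm and the proof of Theorem 1

> **Algorithm 1** (parameter $\eta<0$ for losses, $\eta>0$ for gains).
>
> Draw $\theta\sim\beta_0$ once, and set $z=1+i\theta$. Obtain $X_1\in\mathbb C^{n\times k}$ by orthonormalizing an independent standard complex Gaussian matrix. In trial $t$:
>
> 1. Play a random real rank-$k$ projector $P_t$ with conditional mean $\operatorname{Re}(X_tX_t^*)$.
> 2. Obtain $X_{t+1}$ by orthonormalizing the columns of $X_t+(e^{\eta z/2}-1)A_tX_t$.

**Implementing step 1.** For $k=1$, write $X_t=x+iy$ with $x,y$ real. Play the direction of $x$ with probability $\|x\|^2$, and the direction of $y$ otherwise.

For general $k$, the matrix $W=\operatorname{Re}(X_tX_t^*)$ is the average of a rank-$k$ projector and its complex conjugate. Its eigenvalues therefore lie in $[0,1]$ and sum to $k$. A thin singular value decomposition of $[\operatorname{Re}X_t,\operatorname{Im}X_t]$ gives its nonzero eigenvalues $w_j$ and real orthonormal eigenvectors.

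Partition $[0,k)$ into half-open intervals of lengths $w_j$, and draw $\xi$ uniformly from $[0,1)$. Select the eigenvectors whose intervals meet $\xi+\mathbb Z$. Exactly $k$ are selected, the $j$-th with probability $w_j$. The projector onto their span has mean $W$.

The stated time and memory bounds follow. Because $\operatorname{Im}(X_tX_t^*)$ is antisymmetric,

$$\mathbb E\big[\langle P_t,A_t\rangle\mid X_t\big]=\operatorname{tr}(X_t^*A_tX_t). \tag{2}$$

**Telescoping.** Write $F_t(z)X_t=X_{t+1}R_t$ with $R_t\in\mathbb C^{k\times k}$. For positive definite $C$ we have $\ln\det C\le\operatorname{tr}(C-I)$. Together with (1), this gives

$$\ln\det(R_t^*R_t)\le(e^{\eta\operatorname{Re}z}-1)\operatorname{tr}(X_t^*A_tX_t).$$

With $B=0$ we have $M(z)X_1=X_{T+1}R_T\cdots R_1$. Summing over $t$,

$$
(e^{\eta\operatorname{Re}z}-1)\sum_{t}\operatorname{tr}(X_t^*A_tX_t)\ \ge\ \ln\det\big(X_1^*M(z)^*M(z)X_1\big). \tag{3}
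$$

This holds for every orthonormal $X_1$ and every $z$ for which the factors are invertible.

**The random start.** Condition on $\theta$, and let $U$ contain the top $k$ right singular vectors of $M=M(1+i\theta)$. Then $M^*M\succeq U\operatorname{diag}(\sigma_1^2,\dots,\sigma_k^2)U^*$, so

$$
\ln\det(X_1^*M^*MX_1)\ge\sum_{r\le k}\ln\sigma_r^2+\ln|\det(U^*X_1)|^2. \tag{4}
$$

Let $Z$ be the Gaussian matrix defining $X_1$. Then

$$|\det(U^*X_1)|^2=\frac{|\det(U^*Z)|^2}{\det(Z^*Z)},$$

and $U^*Z$ is a $k\times k$ standard complex Gaussian matrix.

By Gram–Schmidt, the Gram determinant of an $r\times k$ standard complex Gaussian matrix is a product of Gamma variables with shapes $r,r-1,\dots,r-k+1$. The logarithm of a Gamma variable of shape $j$ has mean $\psi(j)$, where the digamma function satisfies $\psi(j+1)=\psi(j)+1/j$. Therefore

$$
\mathbb E\ln|\det(U^*X_1)|^2=-\sum_{j=1}^k\big(\psi(n-k+j)-\psi(j)\big)=-\Lambda. \tag{5}
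$$

Combining (2)–(5) with Lemma 6 gives

$$
(e^\eta-1)\,\mathbb E\sum_t\langle P_t,A_t\rangle\ \ge\ \max_P\,\langle P,\eta S_T\rangle-\Lambda, \tag{6}
$$

where the maximum is over rank-$k$ projectors.

**Tuning.** For losses, take $\eta=-\ln(1+a)$ with $a=\sqrt{2\Lambda/\hat L}$. Since $(1+a)\ln(1+a)\le a+a^2/2$, inequality (6) gives

$$
\mathbb E\sum_t\langle P_t,A_t\rangle\le\frac{1+a}{a}\big(L^*\ln(1+a)+\Lambda\big)\le L^*+\frac{a\hat L}2+\frac\Lambda a+\Lambda=L^*+\sqrt{2\hat L\Lambda}+\Lambda. \tag{7}
$$

For gains, take $\eta=\ln(1+a)$ with $a=\sqrt{2\Lambda/\hat G}$. Since $\ln(1+a)\ge a-a^2/2$,

$$\mathbb E\sum_t\langle P_t,A_t\rangle\ge G^*-\frac{a\hat G}2-\frac\Lambda a=G^*-\sqrt{2\hat G\Lambda}.$$

This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Regret can be negative, so a bound on its mean does not show that a good step size is likely. We prove this separately, by the classical Domar argument for subharmonic functions. Set

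$$
\gamma=\min\Big\{1,\sqrt{\ell/\hat L}\Big\},\quad \eta=-\gamma,\quad b=1+\hat L,\quad K=\lceil\log_2(4b)\rceil,\quad m=\lceil11K^3\ln(2/\delta)\rceil .
$$

Run $m$ independent copies of Algorithm 1, but draw each copy's $z$ uniformly from the rectangle

$$\mathcal R=\{z:\ \tfrac12\le\operatorname{Re}z\le\tfrac32,\ |\operatorname{Im}z|\le K\}.$$

**A good step size exists.** Let $v$ be a unit eigenvector of $S_T$ with eigenvalue $L^*$. Define

$$g(z)=\max\Big\{0,\ 1+\ln\big|e^{\gamma zL^*/2}\,v^\top M(z)v\big|\Big\}.$$

This function is continuous and subharmonic. By (1), $\|M(z)\|\le1$ when $\operatorname{Re}z\ge0$. Hence $g\le b$ when $0\le\operatorname{Re}z\le2$.

Lemma 6 with $j=1$ gives $\mathbb Eg(1+i\theta)\ge1$. Also

$$\Pr\big(|\theta|>K-\tfrac12\big)\le2\cdot2^{-K}\le\frac1{2b}.$$

So there is a point $z_0=1+i\theta_0$ with $|\theta_0|\le K-\frac12$ and $g(z_0)\ge\frac12$. The closed disc of radius $\frac12$ about $z_0$ lies in $\mathcal R$.

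**Many step sizes are good.** Put $\Omega=\{z\in\mathcal R:g(z)>0\}$ and $r=1/(2K)$. Suppose that $\Omega$ has area at most $\pi r^2/2$. By the sub-mean-value inequality, every closed disc of radius $r$ in $\mathcal R$ then contains a point where $g$ is at least twice its value at the centre.

Apply this $K$ times, starting from $z_0$. All the discs stay within distance $\frac12$ of $z_0$. We reach a point of $\mathcal R$ where $g\ge2^{K-1}\ge2b$, a contradiction. Since $\mathcal R$ has area $2K$, it follows that

$$\Pr(z\in\Omega)\ge\frac{\pi}{16K^3}.$$

**Some copy is good.** Given $z$, the squared overlap of $X_1$ with a top right singular vector of $M(z)$ is at least $1/(2n)$ with probability $(1-\frac1{2n})^{n-1}\ge\frac12$. So, with probability at least $1/(11K^3)$, a given copy satisfies

$$\ln\|M(z)X_1\|^2\ge-\gamma'L^*-2-\ln(2n),\qquad\text{where }\gamma'=\gamma\operatorname{Re}z\in[\gamma/2,\,3\gamma/2].$$

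By (3) and the inequality $1/(1-e^{-x})\le1+1/x$, such a copy has

$$\sum_tX_t^*A_tX_t\le\Big(1+\frac1{\gamma'}\Big)\big(\gamma'L^*+2+\ln(2n)\big)=L^*+O\big(\sqrt{\hat L\ell}+\ell\big).$$

With probability at least $1-\delta/2$, at least one of the $m$ copies satisfies this bound.

**Combining the copies.** Run scalar Hedge with rate $\gamma$ over the copies, using the losses $X_t^*A_tX_t\in[0,1]$. These require no further products with $A_t$. In each trial, sample a copy from the Hedge distribution and play its step 1.

If the best copy has total loss $L'$, the total mixture loss $\mu$ is at most $(\gamma L'+\ln m)/(1-e^{-\gamma})$ [FS97]. On the event above, this gives $\mu\le L^*+O(\sqrt{\hat L\ell}+\ell)$.

Conditionally on the copies' initial draws, the realized losses are independent, lie in $[0,1]$, and have total mean $\mu$. By Bernstein's inequality, their sum is at most $\mu+O(\sqrt{\mu\ell}+\ell)$ with probability at least $1-\delta/2$. A union bound completes the proof. ∎

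## 5. Proof of Theorem 3

We give each trial its own independent run of Algorithm 1 and advance these runs together in blocks. Let

$$\gamma=\ln\Big(1+\sqrt{2\Lambda/\hat L}\Big)\le1,\qquad\eta=-\gamma,$$

and let $J$ be the least power of two with $J\ge T^3$. Since $k=1$, we have $\Lambda=H_{n-1}$.

Split time into blocks of $d$ trials, the last possibly shorter. For the block $\tau+1,\dots,\tau'$:

1. Compute $C=(I-\gamma S_\tau/(2J))^J$ by repeated squaring.
2. For each $t$ in the block, draw a fresh independent copy $(\theta_t,u_t)$ of $(\theta,u)$ and set $y_t=Cu_t$.
3. In trial $t$, play step 1 of Algorithm 1 with the vector $y_t/\|y_t\|$. Then replace $y_s$ by $F_t(1+i\theta_s)y_s$ for every later $s$ in the block.

**Cost.** Step 2 and each execution of step 3 cost $O(\mathrm{MM}(n,d))$. Step 1 costs $O(\mathrm{MM}(n,n)\log T)$. It is unnecessary in the first block, where $C=I$, and otherwise we charge it to the preceding $d$ trials. This gives the stated cost.

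**A deterministic inequality.** For $0\le x\le\frac12$ we have $x\le-\ln(1-x)\le x+x^2$. Consequently $C=e^{\eta B/2}$ for a real symmetric $B$ with

$$\|B-S_\tau\|\le\frac{\gamma T^2}{2J}\le\frac1{2T}.$$

Fix any loss sequence, and let $W_t$ be the mean of $P_t$ on that sequence. It is a deterministic function of $A_1,\dots,A_{t-1}$. Within a block, $W_t$ is also the mean play of a single run of Algorithm 1 started at $Cu/\|Cu\|$. Applying (2) and (3) to that run gives

$$
(e^\eta-1)\sum_{t=\tau+1}^{\tau'}\langle W_t,A_t\rangle\ \ge\ \mathbb E\ln\big\|F_{\tau'}(1+i\theta)\cdots F_{\tau+1}(1+i\theta)\,Cu\big\|^2-\Phi(\eta B).
$$

Given $\theta$, the vector $e^{i\eta\theta B/2}u$ is uniform on the sphere. We may therefore replace $C$ by $e^{\eta(1+i\theta)B/2}$ inside the expectation. By Lemma 7, the right side is at least

$$\Phi\big(\eta(B+S_{\tau'}-S_\tau)\big)-\Phi(\eta B)\ \ge\ \Phi(\eta S_{\tau'})-\Phi(\eta S_\tau)-\frac\gamma T .$$

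Sum over the at most $T$ blocks and use $\Phi(\eta S_T)\ge-\gamma L^*-\Lambda$. This gives

$$(1-e^{-\gamma})\sum_t\langle W_t,A_t\rangle\le\gamma L^*+\Lambda+\gamma .$$

Now $\gamma/(1-e^{-\gamma})\le2$. By the calculation in (7), every sequence with $L^*\le\hat L$ satisfies

$$\sum_t\langle W_t,A_t\rangle-L^*\le\sqrt{2\hat L\Lambda}+\Lambda+2. \tag{8}$$

**Adaptivity.** The pair $(\theta_t,u_t)$ and the rounding coin of trial $t$ affect no earlier play. They are therefore independent of $(A_1,\dots,A_t)$, even against an adaptive adversary. Hence $\mathbb E\langle P_t,A_t\rangle=\mathbb E\langle W_t,A_t\rangle$. Taking expectations in (8) proves the theorem. ∎

## 6. Proof of Theorem 4

The adversary will force the learner to find a new approximate null vector of a hidden matrix in most trials. The Wishart instance and the conditioning argument follow [BHSW20]. Related rank-dependent lower bounds for offline low-rank approximation appear in [MV26].

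Let $q=(p+1)T$ and $s=1/(4(p+1))$, so that $n\ge400q^2/s^2$. Let $Z\in\mathbb R^{n\times(n-T)}$ have independent $N(0,1/n)$ entries, and put $Q=ZZ^\top$.

**Lemma 8.** *Let $v_1,\dots,v_q$ be orthonormal vectors, each $v_i$ determined by $Qv_1,\dots,Qv_{i-1}$ and by randomness independent of $Z$. Put $V=[v_1,\dots,v_q]$ and $H=V^\top QV$. Then $H$ is almost surely positive definite, and with probability at least $3/4$,*

$$\det\Big(I+\frac{s^2}2H^{-1}\Big)\le(1-s)^{-q}.$$

*Proof.* Condition on the independent randomness. Write the component of $Z^\top v_i$ orthogonal to $u_1,\dots,u_{i-1}$ as $\rho_iu_i$, where $\|u_i\|=1$ and $\rho_i\ge0$. Since $Z^\top v_j\in\operatorname{span}(u_1,\dots,u_j)$, we have

$$Zu_i=\rho_iv_i+g_i\qquad\text{with } g_i\perp v_1,\dots,v_i .$$

At step $i$, reveal $Z^\top v_i$ and then $Zu_i$. Together with the earlier information, this determines $Qv_i$.

Before step $i$, the unrevealed part of $Z$ is its block between $\{v_j\}_{j<i}^\perp$ and $\{u_j\}_{j<i}^\perp$. Conditionally on the past, this block has independent $N(0,1/n)$ entries. This follows by induction from rotation invariance: each step reveals one row of the block and then one column of the remainder, each in a direction that is already determined. Conditionally on the past, we therefore have

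$$n\rho_i^2\sim\chi^2_{n-T-i+1},$$

and $\sqrt n\,g_i$ is standard Gaussian in $\{v_1,\dots,v_i\}^\perp$. In particular $\rho_i>0$ almost surely.

Let $D=\operatorname{diag}(\rho_i)$, $\Gamma=[g_1,\dots,g_q]$ and $N=V^\top\Gamma$. Then $N$ is strictly lower triangular and $V^\top Z[u_1,\dots,u_q]=D+N$. Hence

$$H=(D+N)(D+N)^\top,\qquad\det H=\det D^2>0 .$$

Because $T\le q$ and $n\ge4q^2$, both $\mathbb E(\rho_i^2-1)^2$ and $\mathbb E(\|g_i\|^2-1)^2$ are at most $3/n$. Also $\mathbb E(g_i^\top g_j)^2\le1/n$ for $i\ne j$. Thus

$$\mathbb E\big[\|D^2-I\|_F^2+\|\Gamma^\top\Gamma-I\|_F^2\big]\le\frac{6q^2}n\le\frac{s^2}{64}.$$

By Markov's inequality, with probability at least $3/4$ we have both $D^2\succeq(1-s/4)I$ and $NN^\top\preceq(1+s/4)I$. On this event,

$$
\big(D+(1-s)N\big)\big(D+(1-s)N\big)^\top=(1-s)H+s\big(D^2-(1-s)NN^\top\big)\succeq(1-s)\Big(H+\frac{s^2}2I\Big).
$$

By triangularity, the left side has determinant $\det D^2=\det H$. Taking determinants proves the lemma. ∎

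**The adversary.** Write $P_t=x_tx_t^\top$, and let $\Pi_t$ be the projector onto $\operatorname{span}(x_1,\dots,x_{t-1})$. If $\|Z\|\le3$, the adversary plays

$$A_t=\frac{Q+\Pi_t}{10}.$$

Otherwise it plays $A_t=0$. The second case has probability at most $e^{-n/2}$ by the standard Gaussian norm bound [DS01]. Since $\dim\ker Q\ge T$, some unit vector in $\ker Q$ is orthogonal to $x_1,\dots,x_{T-1}$. Hence $L^*=0$.

**The analysis.** Consider the run in which $A_t=(Q+\Pi_t)/10$ regardless of $\|Z\|$. On illegal inputs, extend the learner arbitrarily within its query budget. This run agrees with the real one when $\|Z\|\le3$.

Each query can be simulated by one product with $Q$. Append $x_1,\dots,x_T$ to the queries, orthonormalize, and pad to $q$ vectors. Lemma 8 applies, and every $x_t$ lies in the range of $V$. Assume that the event of the lemma holds.

Suppose that $j\ge T/2$ trials satisfy $x_t^\top(Q+\Pi_t)x_t\le s^2/16$, and let $X$ have these $x_t$ as its columns. Each column has squared distance at least $\frac12$ from the span of the earlier columns, so $\det(X^\top X)\ge2^{-j}$. By Hadamard's inequality, $\det(X^\top QX)\le(s^2/16)^j$.

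The compression of $Q$ to the range of $X$ therefore has determinant at most $(s^2/8)^j$. By Cauchy interlacing, the product of the $j$ smallest eigenvalues of $H$ obeys the same bound. Hence

$$2^T\le4^j\le\det\Big(I+\frac{s^2}2H^{-1}\Big)\le(1-s)^{-q}\le e^{4sq/3}=e^{T/3},$$

a contradiction.

So more than $T/2$ trials have loss greater than $s^2/160$. In the real run this happens with probability at least $\frac34-e^{-n/2}\ge\frac12$. Losses are nonnegative and $L^*=0$, so the expected regret is at least

$$\frac{Ts^2}{640}=\frac{T}{10240(p+1)^2}.\qquad∎$$

## 7. Scope

Like the perturbed-leader and sketching algorithms, Algorithm 1 samples its prediction without writing down the mean density matrix. We do not claim a deterministic $O(n^2)$ algorithm, and we do not analyse finite precision. Against adaptive adversaries, Theorem 3 gives almost quadratic amortized time. Whether exactly $O(n^2)$ is possible there remains open, and Theorem 4 shows that such an algorithm would need more than a bounded number of matrix–vector queries per trial.

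## References

- [AK07] S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
- [AL17] Z. Allen-Zhu, Y. Li. Follow the compressed leader: faster online learning of eigenvectors and faster MMWU. ICML 2017.
- [BHSW20] M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. COLT 2020.
- [CDST19] Y. Carmon, J. Duchi, A. Sidford, K. Tian. A rank-1 sketch for matrix multiplicative weights. COLT 2019.
- [CW90] D. Coppersmith, S. Winograd. Matrix multiplication via arithmetic progressions. J. Symbolic Comput. 9, 1990.
- [dA08] A. d'Aspremont. Smooth optimization with approximate gradient. SIAM J. Optim. 19, 2008.
- [DS01] K. Davidson, S. Szarek. Local operator theory, random matrices and Banach spaces. Handbook of the Geometry of Banach Spaces I, 2001.
- [FS97] Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. J. Comput. Syst. Sci. 55, 1997.
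- [Gar23] D. Garber. From Oja's algorithm to the multiplicative weights update method with applications. arXiv:2310.15559.
- [GHM15] D. Garber, E. Hazan, T. Ma. Online learning of eigenvectors. ICML 2015.
- [Hir52] I. I. Hirschman. A convexity theorem for certain groups of transformations. J. Analyse Math. 2, 1952.
- [HKT17] F. Hiai, R. König, M. Tomamichel. Generalized log-majorization and multivariate trace inequalities. Ann. Henri Poincaré 18, 2017.
- [HKW10] E. Hazan, S. Kale, M. Warmuth. On-line variance minimization in $O(n^2)$ per trial? COLT 2010, 314–315.
- [KW15] W. Kotłowski, M. Warmuth. PCA with Gaussian perturbations. arXiv:1506.04855.
- [Lin26] Linear regret for Oja's algorithm under oblivious rank-one rewards. arXiv:2612.14446.
- [LU18] F. Le Gall, F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith–Winograd tensor. SODA 2018.
- [MV26] Matrix-vector complexity of low-rank approximation. arXiv:2609.35840.
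- [NKW16] J. Nie, W. Kotłowski, M. Warmuth. Online PCA with optimal regret. JMLR 17, 2016.
- [Oja82] E. Oja. Simplified neuron model as a principal component analyzer. J. Math. Biol. 15, 1982.
- [SBT17] D. Sutter, M. Berta, M. Tomamichel. Multivariate trace inequalities. Comm. Math. Phys. 352, 2017.
- [TRW05] K. Tsuda, G. Rätsch, M. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. JMLR 6, 2005.
- [Uzn26] P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
- [WK06] M. Warmuth, D. Kuzmin. Online variance minimization. COLT 2006.
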